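\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Rc}{\check R}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Factorized Time Evolution and the Exact\\[2mm] Light Cone of the Heisenberg Chain}\\[8mm]
{\bf Abstract}
\end{center}
{\small The Heisenberg equations of a spin chain with a unitary R-matrix are solved, up to an exponentially small error, by a finite product of transfer matrices at complex conjugate points. This determines the Lieb--Robinson velocity of the spin-$\frac12$ XXZ chain for every anisotropy: it is the largest velocity of a spinon. For $H=\sum {\bf S}_x\cdot{\bf S}_{x+1}$ it equals $\pi/2$.}

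\section{Introduction}

For a classical integrable system with a Lax pair, integrating the equations of motion amounts to solving a factorization problem in a Lie group \cite{STS}, \cite{FT}. This description is useful because the factorization can be analysed. For a loop group it is a Riemann--Hilbert problem, and by moving the contour one finds where in space and time the solution is small.

The quantum inverse scattering method \cite{KBI} supplies Lax operators and commuting transfer matrices for spin chains. Jur\v co and Schlieker \cite{JS} showed that the Heisenberg equations of such chains are again solved by a factorization, now in a quantum group. Their factors are built from exponentials of operators on the whole chain, and it is not clear how to estimate them uniformly in its length. So the first question about the solution, how fast it spreads, is left open. By the theorem of Lieb and Robinson \cite{LR}, \cite{NS} the speed is finite, and the general bounds on it have been much improved \cite{WH}, but these bounds make no use of integrability. Numerical work \cite{BEL} and generalized hydrodynamics \cite{CDY}, \cite{BCDF}, \cite{GHKV} indicate that fronts in an integrable chain move with dressed quasiparticle velocities, which depend on the state. The Lieb--Robinson velocity is defined by operator norms, so it involves all states at once. To our knowledge its value for the Heisenberg chain has not been determined.

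We prove a different factorization theorem, one that can be estimated. The evolution over a time $t$, followed by a shift by $m$ sites, is a product of $m$ transfer matrices up to an exponentially small error, as soon as $m/|t|$ exceeds an explicit number $v_*$. Transfer matrices move observables in one direction only, so no signal is faster than $v_*$. For the XXZ chain we also prove that $v_*$ is attained. Thus its Lieb--Robinson velocity is exactly the maximal spinon velocity computed in \cite{dCP}, \cite{JKM}. For the permutation chain $\sum P_{x,x+1}$, with any number of states per site, the velocity is $\pi$.

Several ingredients have predecessors. Transfer matrices serve as discrete time evolutions in \cite{DdV}, \cite{VZP}, where continuous time is recovered as a limit of small steps. Positivity of the R-matrix at conjugate points was used in \cite{MTV} for a question of real algebraic geometry. Logarithmic derivatives of transfer matrices were shown to be quasilocal in the Hilbert--Schmidt norm in \cite{IMP}; here we need the operator norm. Our lower bound compares energy with energy current, as in the study of chains perturbed by this current \cite{Ts}, \cite{Fr}.

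Section 2 shows that a pair of Lax operators at conjugate points is unitary and draws the basic estimate from this. Section 3 describes the dynamics generated by transfer matrices on a long ring. Section 4 contains the factorization theorem and the upper bound on the velocity, for a general R-matrix. Section 5 proves that the bound is sharp for the XXZ chain. Appendix 1 proves a quadrature formula, and Appendix 2 constructs the Bethe vectors used in Section 5.

We quote the existence of the infinite-volume dynamics, the standard formulas of the algebraic Bethe ansatz including the norm formula, and the ground state energy of the XXZ chain. Each is stated where it is used. Neither the string hypothesis nor completeness of the Bethe ansatz is needed.

\section{Unitary Lax operators}

Attach a copy of $V=\mathbb C^d$ to each site of $\mathbb Z$, and let $\cA_I$ be the norm-closed algebra of observables localized in $I\subset\mathbb Z$. Let $h$ be a Hermitian operator on $V\otimes V$, let $h_x$ be its copy on the sites $x,x+1$, and put $H=\sum h_x$. We write $A(t)$ for the solution of $\dot A=i[H,A]$. For local $A$ it is the norm limit of the evolutions with the Hamiltonians $H_N$ of rings of $N$ sites \cite{BR}. For $x\ge1$ put
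\begin{equation}
\cC(x,t)=\sup\big\{\|[A(t),B]\| :\ A\in\cA_{[x,\infty)},\ B\in\cA_{(-\infty,0]},\ \|A\|,\|B\|\le1\big\}.
\end{equation}
The {\em Lieb--Robinson velocity} is the infimum of those $v$ for which there are $C,\mu>0$ with
\begin{equation}
\cC(x,t)\le C e^{-\mu(x-v|t|)}\qquad\mbox{for all } x\ge1,\ t\in\mathbb R. \label{LR}
\end{equation}

The normalized partial trace $\E_I$ over $I$ is an average of conjugations by unitaries $u\in\cA_I$. Hence
\begin{equation}
\|Y-\E_IY\|\le\sup_u\|[Y,u]\|,\qquad \|Y-\E_IY\|\le\sum_{y\in I}\|Y-\E_{\{y\}}Y\|. \label{av}
\end{equation}
Apply this to $Y=B(-t)$ and sum a geometric series. It follows that (\ref{LR}) need only be proved for $A$ acting on the single site $x$. The same argument reduces $B$ to a single site, so the definition agrees with the usual one.

Let $P$ be the flip on $V\otimes V$. We assume that there is a function $R(z)$, holomorphic in a strip $|\im z|<\eta$, which satisfies there the Yang--Baxter equation
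\[
R_{12}(z-w)R_{13}(z)R_{23}(w)=R_{23}(w)R_{13}(z)R_{12}(z-w),
\]
and for which $\Rc=PR$ obeys
\begin{equation}
\Rc(0)=1,\quad \Rc(z)\Rc(-z)=1,\quad \Rc(z)^*=\Rc(-\bar z),\quad h=-iJ\Rc'(0) \label{R}
\end{equation}
with some $J>0$. The simplest example is $\Rc(z)=(1+izP)/(1+iz)$, with $\eta=J=1$ and $h=P-1$. Spectral parameters will always be taken from the narrower strip
\[
\Sigma=\{z:\ |\im z|<\eta/2\}.
\]

For an auxiliary copy $a$ of $V$, the monodromy matrix of an interval $I=[x,y]$ is $T_a(z)=R_{ay}(z)\cdots R_{ax}(z)$. Our assumptions give
\begin{equation}
T_a(z)^*=T_a(\bar z)^{-1},\qquad
\Rc_{ab}(z-w)\,T_a(z)T_b(w)=T_a(w)T_b(z)\,\Rc_{ab}(z-w). \label{RTT}
\end{equation}
So $T_a(z)$ is unitary for real $z$. For non-real $z$ unitarity is restored by a second auxiliary space.

\begin{proposition}
For $z\in\Sigma$ the matrix $G=\Rc_{ab}(z-\bar z)$ is positive definite, and $G^{1/2}\,T_a(z)T_b(\bar z)\,G^{-1/2}$ is unitary for every interval.
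\end{proposition}

\begin{proof}
By (\ref{R}), $\Rc(iy)$ is Hermitian and invertible for $|y|<\eta$. It equals $1$ at $y=0$, so it is positive definite. Put $W=T_a(z)T_b(\bar z)$. By (\ref{RTT}), $(W^*)^{-1}=T_a(\bar z)T_b(z)$ and $GW=(W^*)^{-1}G$. Thus $W^*GW=G$.
\end{proof}

Now take $k$ auxiliary spaces and write
\[
W_I=T_1(z_1)\cdots T_k(z_k)
\]
for the product of monodromy matrices of $I$. If $I$ consists of $I'$ followed by $I''$, then $W_I=W_{I''}W_{I'}$. Let $\E$ be the normalized trace over the auxiliary spaces, and let $\Pi=1-\E$.

\begin{lemma}
Fix $k$ and a compact subset of $\Sigma$ containing $z_1,\dots,z_k$. There are constants $C$ and $q<1$, depending only on these data and on $R$, with the following property. If $Y$ acts trivially on the sites of $I$, and $I'$ is an initial segment of $I$ (possibly $I$ itself), then
\begin{align}
\|W_IYW_I^{-1}\|&\le C\|Y\|, \label{bd}\\
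\|W_IYW_I^{-1}-\E(W_{I'}YW_{I'}^{-1})\|&\le Cq^{|I'|}\|Y\|. \label{tail}
\end{align}
Here $Y$ may act on the auxiliary spaces and on sites outside $I$.
\end{lemma}

\begin{proof}
Add $k$ new auxiliary spaces and put
\[
\hat W=W_I\,T_{k+1}(\bar z_1)\cdots T_{2k}(\bar z_k).
\]
The new factors commute with $Y$, so $\hat WY\hat W^{-1}=W_IYW_I^{-1}$. By (\ref{RTT}), two neighbouring parameters $z,w$ in this product are exchanged by conjugation with $\Rc(z-w)$, which is invertible since $|\im(z-w)|<\eta$. Bring the parameters into the order $z_1,\bar z_1,\dots,z_k,\bar z_k$ and use Proposition 1. This shows that $\hat W$ is conjugate to a unitary operator by a matrix which acts on the auxiliary spaces and does not depend on $I$. That matrix and its inverse are bounded on compact sets of parameters, which proves (\ref{bd}).

We claim that $\Pi(W_IYW_I^{-1})$ vanishes to order at least $\lfloor |I|/k\rfloor$ at $z_1=\dots=z_k=0$. Let $I''$ be the last $k$ sites of $I$, and let $Z$ be the result of conjugating $Y$ by the monodromy of the preceding sites. Since $\E Z$ commutes with $W_{I''}$,
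\[
\Pi(W_IYW_I^{-1})=\Pi\big(W_{I''}(\Pi Z)W_{I''}^{-1}\big).
\]
At the origin $W_{I''}$ is a permutation which exchanges the $k$ auxiliary spaces with the $k$ sites of $I''$. It takes operators that are trivial on $I''$ to operators annihilated by $\Pi$. So the right side vanishes to a higher order than $\Pi Z$, and the claim follows by induction.

The variables $w_i=\tanh(\pi z_i/2\eta)$ map $\Sigma^k$ onto the unit polydisc. Choose $r<r'<1$ so that our compact set lies in $|w|\le r$. By (\ref{bd}), $\Pi(W_IYW_I^{-1})$ is bounded on the polydisc of radius $r'$, uniformly in $I$. The Schwarz lemma, applied on complex lines through the origin, bounds it by $C(r/r')^{\lfloor|I|/k\rfloor}\|Y\|$ on the polydisc of radius $r$. This is (\ref{tail}) for $I'=I$. In general the operator in (\ref{tail}) is $\Pi(W_{I'}YW_{I'}^{-1})$ conjugated by $W_{I\setminus I'}$, and (\ref{bd}) applies to this conjugation.
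\end{proof}

\section{Dynamics generated by the transfer matrices}

Consider a ring of $N$ sites. We write $T$ and $W$ for the monodromies of the whole ring, and $\tr$ for the trace over the auxiliary spaces. The transfer matrices $\tau(z)=\tr T(z)$, $z\in\Sigma$, commute by (\ref{RTT}). The operator $\tau(0)$ is the unitary shift, which moves observables from site $x$ to site $x+1$. Put
\[
U=\tau(z_1)\cdots\tau(z_k)=\tr W .
\]
Neither $\tr W$ nor $\tr W^{-1}$ depends on the site at which the monodromy starts. In this section $k$ is fixed, and all estimates are in operator norm, uniformly for parameters in a compact subset of $\Sigma$.

\begin{lemma}
We have $U\,\tr W^{-1}=1+O(q^N)$. In particular $U$ is invertible for large $N$. For any operator $M$ on the ring and the auxiliary spaces,
\begin{equation}
\tr(MW)\,U^{-1}=\E M+O\big(\|\Pi M\|+q^N\|M\|\big). \label{trace}
\end{equation}
\end{lemma}

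\begin{proof}
Let $e_{ij}$ be the matrix units of the total auxiliary space. Since $\sum e_{ij}W^{-1}e_{ji}=\tr W^{-1}$,
\[
\tr(MW)\,\tr W^{-1}=\sum_{i,j}\tr\big(M\,(We_{ij}W^{-1})\,e_{ji}\big).
\]
Replace $M$ by $\E M$, and $We_{ij}W^{-1}$ by $\E(We_{ij}W^{-1})$. By Lemma 1 the error is the one in (\ref{trace}). What remains is $\E M\sum_i\E(We_{ii}W^{-1})=\E M$. The case $M=1$ is the first assertion. It gives $U^{-1}=(\tr W^{-1})(1+O(q^N))$, and (\ref{trace}) follows.
\end{proof}

The first consequence is that transfer matrices do not move observables to the left.

\begin{proposition}
Fix $z_1,\dots,z_k\in\Sigma$. Let $A$ act on site $1$, and let $B$ be a fixed local observable on sites $\le0$, the sites being read modulo $N$. Then $\|[UAU^{-1},B]\|\to0$ as $N\to\infty$.
\end{proposition}

\begin{proof}
Start the monodromy at site $1$. Then $UA=\tr(MW)$, where
\[
M=WAW^{-1}=W_{[2,N]}\,Y\,W_{[2,N]}^{-1},\qquad Y=W_{\{1\}}AW_{\{1\}}^{-1}.
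\]
By (\ref{tail}), $M$ is exponentially close to an observable supported in $[1,N/2]$. By (\ref{trace}) the same is true of $UAU^{-1}$. For large $N$ this observable commutes with $B$.
\end{proof}

The second consequence concerns the commuting operators
\[
X(z)=-i\,\tau'(z)\tau(z)^{-1}.
\]

\begin{proposition}
For large $N$, and for every observable $A$ acting on one site,
\begin{equation}
\|X(z)\|\le CN,\quad \|[X(z),A]\|\le C\|A\|,\quad \|X(z)-X(\bar z)^*\|\le CNq^N. \label{X}
\end{equation}
\end{proposition}

\begin{proof}
The derivative $\tau'$ is a sum of $N$ terms, one for each differentiated factor $R_{ax}$. In the term with index $x$, start the monodromy at $x$. Then this term is $\tr(M_xT)$, where $M_x$ is $R'_{ax}R_{ax}^{-1}$ conjugated by the monodromy of the sites $x+1,\dots,x+N-1$. Lemmas 1 and 2 give
\[
X(z)=-i\sum_x\E M_x+O(Nq^N).
\]
Each $\E M_x$ is bounded, and it lies within $Cq^r$ of an observable on the sites $x,\dots,x+r$. This proves the first two inequalities.

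By (\ref{RTT}), $\tr T(z)^{-1}=\tau(\bar z)^*$. So $\tau(z)\tau(\bar z)^*=1+\varepsilon(z)$, where $\varepsilon$ is holomorphic and $O(q^N)$. By the Cauchy formula $\varepsilon'=O(q^N)$ too. Differentiation gives
\[
\varepsilon'=iX(z)(1+\varepsilon)-i(1+\varepsilon)X(\bar z)^*,
\]
and the third inequality follows from the first.
\end{proof}

We also need the first two trace identities \cite{KBI}. Let $j_x=i[h_{x-1},h_x]$ be the energy current, so that $\dot h_x=j_x-j_{x+1}$. Expanding $\tau(z)$ to second order, and using $\Rc''(0)=\Rc'(0)^2$, one has for large $N$
\begin{equation}
X(0)=J^{-1}H_N,\qquad X'(0)=-J^{-2}\sum_xj_x. \label{ti}
\end{equation}

\section{Solution to the Heisenberg equations}

Put $K(z)=\int_0^zX(w)\,dw$. On any fixed compact rectangle in $\Sigma$ containing $0$, this is defined for large $N$. Since the transfer matrices commute, $\tau(z)=\tau(0)e^{iK(z)}$. Hence
\begin{equation}
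\tau(z_1)\cdots\tau(z_m)=\tau(0)^m\,e^{itH_N}\,e^{iD},\qquad D=\sum_{j=1}^mK(z_j)-JtK'(0). \label{fac}
\end{equation}
We have to choose points $z_j\in\Sigma$, in conjugate pairs, for which $D$ is small. This is a problem of quadrature with equal weights.

We distinguish two cases. In the {\em periodic case} there is a real $\ell>0$ with $\tau(z+\ell)=\tau(z)$ for all $N$. In the {\em general case} no period is assumed. For $y>0$ define, respectively,
\[
p_y(u)=\sum_{n\in\mathbb Z}\frac1{4y\cosh(\pi(u+n\ell)/2y)}
\qquad\mbox{and}\qquad
p_y(u)=\frac1{4y\cosh(\pi u/2y)} .
\]
The Fourier transform of $p_y$ is $1/(2\cosh yk)$, on the circle and on the line. Put
\begin{equation}
p=p_{\eta/2},\qquad v_*=J\sup_{u\in\mathbb R}\frac{|p'(u)|}{p(u)}. \label{vstar}
\end{equation}
In the general case $v_*=\pi J/\eta$.

The following form of the trapezoidal rule is proved in Appendix 1.

\begin{lemma}
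Let $\Phi$ and $f$ be holomorphic near the strip $|\im u|\le\delta$. Let $f$ be matrix-valued, with period $\ell$. Suppose that $\Phi$ is real on the real line, that $\Phi(u+\ell)=\Phi(u)+n$ for a positive integer $n$, and that $\re\Phi'\ge\beta>0$ in the strip. For real $c$, define real points $u_j$ by $\Phi(u_j)=j+c$. Then
\[
\Big\|\sum_{j=1}^nf(u_j)-\int_0^\ell f\,\Phi'\,du\Big\|\le\frac{\ell}{\pi}\,\frac{\sup\|f'\|}{e^{2\pi\delta\beta}-1},
\]
the supremum being taken over the strip.
\end{lemma}

Fix $v>v_*$. Let $t$ be real and let $m\ge v|t|+1$ be even.

In the general case choose $r<1$ and $\delta>0$ with $re^\delta<1$ and $\pi J\cosh\delta\le v\eta r$. Put
\[
\psi(w)=\frac{2\eta}\pi\operatorname{artanh}(rw),\qquad
\Phi(u)=\frac{mu+2\alpha\sin u}{2\pi},\qquad \alpha=\frac{\pi Jt}{2\eta r},
\]
and $f(u)=K(\psi(e^{iu}))$. The function $\psi$ maps the disc $|w|\le e^\delta$ onto a compact subset of $\Sigma$. Lemma 3 applies with period $2\pi$, $n=m$ and $2\pi\beta=m-v|t|$. The Cauchy formula gives
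\[
\int_0^{2\pi}f\,\Phi'\,du=mK(0)+\alpha\psi'(0)K'(0)=JtK'(0).
\]
Take $c=1/2$ and $z_j=\psi(e^{iu_j})$. Since $\Phi$ is odd and $\Phi(0)$, $\Phi(\pi)$ are integers, the $z_j$ form $m/2$ conjugate pairs. The operator $D$ is exactly the error in Lemma 3.

In the periodic case $X$ has period $\ell$, so (\ref{X}) holds on every closed substrip of $\Sigma$. Write $K(z)=zQ+K_0(z)$, where $Q=\ell^{-1}\int_0^\ell X$ and $K_0$ is periodic. Choose $y<\eta/2$ so close to $\eta/2$ that $J|p_y'|<vp_y$ on the real line. Then choose $\delta<\eta/2-y$ so small that $p_y$ is holomorphic near the strip $|\im u|\le\delta$ and satisfies there
\[
J|\re p_y'|\le v\re p_y,\qquad \re p_y\ge\kappa>0
\]
for some $\kappa$. Put
\[
\Phi(u)=m\int_0^up_y-Jt\,p_y(u),\qquad f(u)=K_0(u+iy)+K_0(u-iy).
\]
Lemma 3 applies with $n=m/2$ and $\beta=\kappa(m-v|t|)$. Expanding $K_0$ in a Fourier series gives
\[
\int_0^\ell f\,\Phi'\,du=mK_0(0)+JtK_0'(0)=Jt\,\big(K'(0)-Q\big).
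\]
The sum $u_1+\dots+u_n$ depends continuously on $c$ and takes every real value. Choose $c$ so that it equals $Jt/2$, and let the $z_j$ be the $m$ points $u_j\pm iy$. The term $zQ$ then contributes $JtQ$ to $\sum K(z_j)$. So $D$ is again exactly the error in Lemma 3.

In both cases $f'$ is a combination of values of $X$ with bounded total weight. We apply Lemma 3 to $f$ and to $[f,A]$, and use the first two inequalities of (\ref{X}). Since the $z_j$ come in conjugate pairs, the third inequality shows that $D-D^*\to0$ as $N\to\infty$. We have proved the factorization theorem.

\begin{theorem}
Let $R$ satisfy the assumptions of Section 2, and let $v>v_*$. There are $C,\mu>0$ with the following property. For every real $t$ and every even $m\ge v|t|+1$ there are points $z_1,\dots,z_m\in\Sigma$, forming conjugate pairs and independent of $N$, such that for all large $N$
\[
\tau(z_1)\cdots\tau(z_m)=\tau(0)^m\,e^{itH_N}\,e^{iD},
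\]
where
\[
\|D\|\le CNe^{-\mu(m-v|t|)},\qquad \|[D,A]\|\le C\|A\|\,e^{-\mu(m-v|t|)}
\]
for every one-site observable $A$. Moreover $\|D-D^*\|\to0$ as $N\to\infty$ at fixed $m$ and $t$.
\end{theorem}

Together with Proposition 2 this confines the solution to a cone.

\begin{theorem}
Under the same assumptions the bound {\rm(\ref{LR})} holds for every $v>v_*$.
\end{theorem}

\begin{proof}
Fix $t$ and an even $m\ge v|t|+1$, and let $U$ be the product in Theorem 1. Let $A$ act on site $1$, let $B$ be a local observable on sites $\le0$, and let both have norm at most $1$. We have
\[
\|e^{iD}Ae^{-iD}-A\|\le e^{\|D-D^*\|}\,\|[D,A]\|\le(C+o(1))\,e^{-\mu(m-v|t|)} .
\]
Conjugation by the unitary operator $\tau(0)^me^{itH_N}$ takes $e^{iD}Ae^{-iD}$ to $UAU^{-1}$. It takes $A$ to $A_{m+1}(t)$, the evolution on the ring of the copy of $A$ on site $m+1$. Now let $N\to\infty$ with $m$ and $t$ fixed. By Proposition 2, on the infinite chain
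\[
\|[A_{m+1}(t),B]\|\le2Ce^{-\mu(m-v|t|)}.
\]
Translating both observables gives the same bound for $A_{m+2}$. For $m<v|t|+1$ such a bound is trivial, with a larger $C$. So (\ref{LR}) holds for one-site $A$, and by (\ref{av}) it holds in general.
\end{proof}

\section{The light cone of the XXZ chain}

Let $d=2$ and
\begin{equation}
h=\tfrac12\big(\sigma^1\otimes\sigma^1+\sigma^2\otimes\sigma^2+\Delta(\sigma^3\otimes\sigma^3-1)\big). \label{xxz}
\end{equation}
Since $h$ is real, $\cC(x,-t)=\cC(x,t)$. Conjugation by $\sigma^3$ on every second site takes $H$ to minus the Hamiltonian with anisotropy $-\Delta$. So $\cC$ depends only on $|\Delta|$, and we assume $\Delta\ge0$. There are three regimes:
\[
\begin{array}{llll}
\Delta=\cos\eta,\ \ 0<\eta\le\pi/2, & \phi(z)=\sinh z, & J=\sin\eta, & \Lambda=\mathbb R;\\
\Delta=1,\ \ \eta=1, & \phi(z)=z, & J=1, & \Lambda=\mathbb R;\\
\Delta=\cosh\eta,\ \ \eta>0, & \phi(z)=\sin z, & J=\sinh\eta, & \Lambda=(-\pi/2,\pi/2).
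\end{array}
\]
The six-vertex matrix $\Rc(z)$ is the identity on parallel spins. On antiparallel spins it is
\[
\frac1{\phi(z-i\eta)}\begin{pmatrix}\phi(-i\eta)&\phi(z)\\ \phi(z)&\phi(-i\eta)\end{pmatrix}.
\]
It satisfies the assumptions of Section 2. The first two regimes are treated as the general case. In the third, $R(z+\pi)=\sigma^3_1R(z)\sigma^3_1$, so we are in the periodic case with $\ell=\pi$. Integrals below are over $\Lambda$, and in the third regime convolutions are taken on the circle $\mathbb R/\pi\mathbb Z$.

Let $e_0$ be the ground state energy per site. We call a state of the infinite chain {\em stationary} if it is invariant under translations and under the time evolution. The next proposition expresses a simple fact: the energy that leaves through the edge of a light cone cannot exceed the energy available inside.

\begin{proposition}
Let $\omega_1$ be a stationary state with $\omega_1(h_x)=e$ and $\omega_1(j_x)=j$. There is a constant $C$ such that, for $t\ge1$, $L=\lceil2v_*t\rceil$ and $1\le x\le L$,
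\begin{equation}
2\|h\|\,L\;\cC(x,t)\ge tj-x(e-e_0)-C. \label{flux}
\end{equation}
\end{proposition}

\begin{proof}
Let $\omega_0$ be a limit of the normalized projections onto the ground states of long rings. It is stationary and $\omega_0(h_x)=e_0$. Also $\omega_0(j_x)=0$, because these projections are real and $j_x$ is imaginary. Let $\omega$ be the product of $\omega_0$ on the sites $\le0$ and $\omega_1$ on the sites $\ge1$. Put
\[
\mathcal E=\sum_{y=-L}^{L-1}(h_y-e_0).
\]
Then $\omega(\mathcal E)=L(e-e_0)+O(1)$ and $\dot{\mathcal E}=j_{-L}-j_L$. By Theorem 2 and (\ref{av}), for $0\le s\le t$ the operators $j_{-L}(s)$ and $j_L(s)$ lie within a distance exponentially small in $t$ of $\cA_{(-\infty,0]}$ and $\cA_{[1,\infty)}$ respectively. Integrating over $s$ gives
\begin{equation}
\omega(\mathcal E(t))=L(e-e_0)-tj+O(1). \label{bal}
\end{equation}

We now bound the left side from below. For $y\ge x$, (\ref{av}) shows that $h_y(t)$ is within $\|h\|\,\cC(x,t)$ of $\cA_{[1,\infty)}$. So $\omega(h_y(t))\ge e-2\|h\|\,\cC(x,t)$. The remaining terms satisfy the operator inequality
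\[
\sum_{y=-L}^{x-1}(h_y-e_0)\ge-2\|h\| .
\]
Indeed, if $E_n$ is the lowest energy of an open chain with $n$ bonds, then filling a long ring with copies of its ground state gives $(n+1)e_0\le E_n+\|h\|$. Therefore
\[
\omega(\mathcal E(t))\ge(L-x)(e-e_0)-2\|h\|L\,\cC(x,t)-2\|h\|.
\]
Comparison with (\ref{bal}) proves (\ref{flux}).
\end{proof}

We obtain suitable states from the Bethe ansatz. For $n=1,2$ put
\[
a_n(\lambda)=\frac1{2\pi i}\,\frac{d}{d\lambda}\log\frac{\phi(\lambda-in\eta/2)}{\phi(\lambda+in\eta/2)},\qquad \theta_n(\lambda)=\int_0^\lambda a_n .
\]
The functions $a_n$ are even and non-negative. Their Fourier transforms are $\sinh((\pi-n\eta)k/2)/\sinh(\pi k/2)$ in the first regime, and $e^{-n\eta|k|/2}$ in the other two. In particular $\hat a_2\ge0$, and
\begin{equation}
p+a_2*p=a_1 . \label{p}
\end{equation}
We use three known results.

\smallskip
(a) Let $N$ be even and $M$ odd. Let $\lambda_1,\dots,\lambda_M\in\Lambda$ be distinct and satisfy
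\begin{equation}
N\theta_1(\lambda_j)-\sum_k\theta_2(\lambda_j-\lambda_k)=I_j\in\mathbb Z. \label{BE}
\end{equation}
If the associated Bethe vector is non-zero, it is a common eigenvector of the $\tau(z)$, with eigenvalue \cite{KBI}
\[
\prod_j\frac{\phi(\lambda_j-z-i\eta/2)}{\phi(\lambda_j-z+i\eta/2)}+O(z^N).
\]
By (\ref{ti}), its energy is $-2\pi J\sum a_1(\lambda_j)$ and its total energy current is $-2\pi J^2\sum a_1'(\lambda_j)$.

(b) This vector is non-zero if the Jacobian determinant of the left sides of (\ref{BE}) is non-zero. This follows from the Gaudin--Korepin norm formula \cite{Kor}.

(c) The ground state energy per site is $e_0=-2\pi J\int a_1p$ \cite{YY}, \cite{Koz}.

\smallskip
The following lemma is proved in Appendix 2.

\begin{lemma}
Let $\rho\ge0$ be a bounded function with compact support in $\Lambda$. Suppose that $\sigma=a_1-a_2*\rho$ is strictly positive and that $\sigma\ge\rho$. Then there is a stationary state with
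\begin{equation}
e=-2\pi J\int a_1\rho,\qquad j=-2\pi J^2\int a_1'\rho . \label{ej}
\end{equation}
\end{lemma}

\begin{proposition}
For every $0<v<v_*$ there is a stationary state with $j>v(e-e_0)$.
\end{proposition}

\begin{proof}
Since $p$ is even, (\ref{vstar}) shows that $Jp'>vp$ on some interval in $\Lambda$. Choose a smooth function $\chi\ne0$ supported in this interval, with $0\le\chi\le p/2$. It will play the role of a density of holes. Define $g$ by $\hat g=\hat a_2/(1+\hat a_2)$. By (\ref{p}), $\hat g=\hat p\,\hat a_2/\hat a_1$. The ratio $\hat a_2/\hat a_1$ is
\[
\frac{\sinh((\pi-2\eta)k/2)}{\sinh((\pi-\eta)k/2)}\qquad\mbox{or}\qquad e^{-\eta|k|/2},
\]
and each of these is the Fourier transform of a non-negative integrable function. So $g\ge0$. The function
\[
\rho_*=p-\chi+g*\chi
\]
is therefore strictly positive and integrable, and $a_1-a_2*\rho_*=\rho_*+\chi$.

Insert $\rho_*$ into (\ref{ej}). Using (c), $a_1-g*a_1=p$ and $\int a_1'p=0$, we find
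\[
e-e_0=2\pi J\int p\,\chi,\qquad j=2\pi J^2\int p'\chi .
\]
So $j>v(e-e_0)$. This strict inequality persists when $\rho_*$ is replaced by its restriction $\rho$ to a sufficiently large compact interval in $\Lambda$. Since $a_2\ge0$, we have $a_1-a_2*\rho\ge\rho_*+\chi$. Thus Lemma 4 applies to $\rho$.
\end{proof}

It remains to evaluate (\ref{vstar}). For $\Delta>1$ the function $p(u)$ is a multiple of $\operatorname{dn}(2\mathbf Ku/\pi)$, where the elliptic functions have nome $e^{-\eta}$, quarter period $\mathbf K$ and complementary modulus $k'$. The maximum of $|\operatorname{dn}'|/\operatorname{dn}$ is $1-k'$. We arrive at the main result.

\begin{theorem}
For every real $\Delta$, the Lieb--Robinson velocity of the XXZ chain {\rm(\ref{xxz})} is
\[
v_*=\begin{cases}
\dfrac{\pi\sin\eta}{\eta}, & |\Delta|=\cos\eta,\quad 0<\eta\le\pi/2,\\[3mm]
\pi, & |\Delta|=1,\\[1mm]
\dfrac{2\mathbf K}{\pi}\,(1-k')\sinh\eta, & |\Delta|=\cosh\eta,\quad\eta>0 .
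\end{cases}
\]
More precisely, {\rm(\ref{LR})} holds for every $v>v_*$, while
\begin{equation}
\liminf_{t\to\infty}\ \cC(\lceil vt\rceil,t)>0\qquad\mbox{for every } 0<v<v_*. \label{low}
\end{equation}
The same statements hold with $v_*=\pi$ for the permutation chain $h=P-1$, for every $d\ge2$.
\end{theorem}

\begin{proof}
The upper bounds are given by Theorem 2. For (\ref{low}), insert the state of Proposition 5 into (\ref{flux}) with $x=\lceil vt\rceil$, divide by $t$, and let $t\to\infty$. This rules out (\ref{LR}) for all velocities below $v_*$.

For $d=2$ the permutation chain is the case $\Delta=1$. For $d>2$, the subspace $(\mathbb C^2)^{\otimes N}$ of a ring is invariant under $H_N$. Extend local observables of the spin-$\frac12$ chain by zero and restrict their commutators to this subspace. This shows that $\cC(x,t)$ is at least as large as for $d=2$.
\end{proof}

A spinon of rapidity $\lambda$ has energy $2\pi Jp(\lambda)$, and its momentum has derivative $\pm2\pi p(\lambda)$. So $v_*$ is the largest spinon velocity. It equals $2$ at the free fermion point and tends to $4$ as $\Delta\to\infty$. For $\sum{\bf S}_x\cdot{\bf S}_{x+1}$, which is half of our Hamiltonian at $\Delta=1$ up to a constant, the velocity is $\pi/2$. A uniform field along the third axis commutes with $H$ and does not change $\cC$.

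Two further conclusions follow for the XXZ chain. By (\ref{low}) and the proof of Theorem 2, the threshold $v_*$ for the number of factors in Theorem 1 cannot be lowered. By (\ref{flux}), Theorem 2 and reflection symmetry, every stationary state satisfies $|j|\le v_*(e-e_0)$ when $\Delta\ge0$, and by Proposition 5 this constant is optimal.

We have not shown that Theorem 2 is sharp for other R-matrices. Nor have we found the speed of spreading in a prescribed state, such as the state of infinite temperature. Theorem 2 gives only an upper bound for that speed.

\section*{Appendix 1: Proof of Lemma 3}

The function $f\circ\Phi^{-1}$ on the real line is smooth and has period $n$. Poisson summation gives
\[
\sum_{j=1}^nf(u_j)=\sum_{k\in\mathbb Z}\int_0^\ell f\,e^{2\pi ik(\Phi-c)}\,\Phi'\,du .
\]
The term $k=0$ is $\int f\,\Phi'$. For $k\ne0$, integration by parts turns the $k$-th term into
\[
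-\frac1{2\pi ik}\int_0^\ell f'\,e^{2\pi ik(\Phi-c)}\,du .
\]
The integrand is periodic. Move the contour to $\im u=\delta$ for $k>0$, and to $\im u=-\delta$ for $k<0$. Since $\Phi$ is real on the real line and $\re\Phi'\ge\beta$, we have $\pm\im\Phi\ge\delta\beta$ on these two lines. So the $k$-th term has norm at most $(\ell/2\pi)\,e^{-2\pi|k|\delta\beta}\sup\|f'\|$. Summing over $k\ne0$ proves the lemma.

\section*{Appendix 2: Bethe vectors with a given density of roots}

We prove Lemma 4 by minimizing the action of Yang and Yang \cite{YY2} in a region where it is convex. We may assume that $\int\rho>0$, since otherwise the fully polarized state will do. Let $\rho$ be supported in $[-b,b]\subset\Lambda$, and put
\[
Z(u)=\theta_1(u)-\int\theta_2(u-\lambda)\rho(\lambda)\,d\lambda,\qquad Z'=\sigma .
\]
As $N\to\infty$ through even values, the points at which $NZ$ is an integer have density $N\sigma\ge N\rho$. We can therefore select an odd number $M=O(N)$ of them, $\lambda^0_1,\dots,\lambda_M^0\in[-b,b]$, so that $N^{-1}\sum\delta_{\lambda^0_j}$ converges weakly to $\rho\,d\lambda$. The integers $I_j=NZ(\lambda_j^0)$ are distinct.

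Let $\Theta_n$ be a primitive of $\theta_n$, and define
\begin{align*}
S(\lambda)&=\sum_j\big(N\Theta_1(\lambda_j)-I_j\lambda_j\big)-\sum_{j<k}\Theta_2(\lambda_j-\lambda_k),\\
Z_\lambda(u)&=\theta_1(u)-\frac1N\sum_k\theta_2(u-\lambda_k).
\end{align*}
Then
\begin{align*}
\partial_jS&=N\big(Z_\lambda(\lambda_j)-Z(\lambda_j^0)\big),\\
\partial_j\partial_kS&=NZ_\lambda'(\lambda_j)\,\delta_{jk}+a_2(\lambda_j-\lambda_k).
\end{align*}
The critical points of $S$ are the solutions of (\ref{BE}), and its Hessian is the Jacobian in (b).

Consider the box $|\lambda_j-\lambda_j^0|\le\epsilon$, $j=1,\dots,M$, where $[-b-\epsilon,b+\epsilon]\subset\Lambda$. For $\lambda$ in the box we have $|Z_\lambda'-\sigma|\le C\epsilon+o(1)$ on $[-b-\epsilon,b+\epsilon]$. The matrix $a_2(\lambda_j-\lambda_k)$ is positive semidefinite because $\hat a_2\ge0$. Hence there are fixed $\epsilon,\kappa>0$ such that $\sigma\ge\kappa$ on this interval and, for large $N$, the Hessian is at least $\kappa N$ throughout the box.

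Let $\lambda$ minimize $S$ in the box. Since $Z_{\lambda^0}\to Z$ uniformly on compact sets, the gradient of $S$ at $\lambda^0$ has Euclidean norm $o(N^{3/2})$. Convexity then gives
\[
\sum_j|\lambda_j-\lambda_j^0|^2=o(N).
\]
So $N^{-1}\sum\delta_{\lambda_j}$ also converges to $\rho\,d\lambda$, and $Z_\lambda\to Z$ uniformly on compact sets. If $\lambda_j=\lambda_j^0\pm\epsilon$ for some $j$, then $\pm\partial_jS\ge N(\kappa\epsilon-o(1))>0$, which contradicts minimality. Thus the minimum is interior and solves (\ref{BE}).

The roots are distinct, because $NZ_\lambda(\lambda_j)=I_j$ and the $I_j$ are distinct. The Hessian is positive definite, so by (b) the Bethe vector is non-zero. By (a) it is an eigenvector of the shift $\tau(0)$ and of $H_N$, and its energy and current per site converge to (\ref{ej}). Any weak limit point of these vector states is the required stationary state.

\end{document}
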